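\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\git}{/\!\!/}
\newcommand{\MDol}{M_{\mathrm{Dol}}}
\newcommand{\MdR}{M_{\mathrm{dR}}}
\newcommand{\MHod}{M_{\mathrm{Hod}}}
\newcommand{\mfg}{\mathfrak g}
\newcommand{\mfk}{\mathfrak k}
\newcommand{\mfp}{\mathfrak p}
\DeclareMathOperator{\CL}{CL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

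\title{Conformal limits and strictly polystable Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Gaiotto's conformal limit exists for every polystable Higgs bundle of degree zero on a compact Riemann surface. It maps each attracting set of the $\C^*$-action on the Dolbeault moduli space biholomorphically onto its counterpart in the de Rham moduli space, so is a bijection between the two spaces. This removes the stability hypothesis on the fixed point from a theorem of Collier--Wentworth.

Our main analytic result shows that along any holomorphic arc in the moduli space, after a finite base change, harmonic metrics can be chosen to vary real analytically, even where the automorphism group jumps.
\end{abstract}

\maketitle

\section{Introduction}

The non-abelian Hodge correspondence of Hitchin, Donaldson, Corlette and Simpson \cite{Hit,Don,Cor,Sim88} identifies two moduli spaces attached to a compact Riemann surface $C$. One is the space $\MDol$ of polystable Higgs bundles of rank $n$ and degree zero, and the other is the space $\MdR$ of semisimple flat connections. The identification passes through a partial differential equation, Hitchin's equation for a harmonic metric, and it is not holomorphic.

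A second way of producing a flat connection from a Higgs bundle was proposed by Gaiotto \cite{Gai}. Let $(E,\Phi)$ be polystable of degree zero. For $R>0$ let $h_R$ be a harmonic metric for $(E,R\Phi)$, with Chern connection $A_R$. For each $\hbar\in\C^*$ the connection
$$\nabla_{R,\hbar}=d_{A_R}+\hbar^{-1}\Phi+\hbar R^2\,\Phi^{*_{h_R}}$$
is flat, and the \emph{conformal limit} is
$$\CL_\hbar(E,\Phi)=\lim_{R\to0}\,[\nabla_{R,\hbar}]\in\MdR,$$
if this exists. Gaiotto conjectured that on the Hitchin section it does exist and is an oper. This was proven by Dumitrescu--Fredrickson--Kydonakis--Mazzeo--Mulase--Neitzke \cite{DFKMMN}.

The most general result we know of is due to Collier--Wentworth \cite{CW}. As $t\to0$, the point $[E,t\Phi]$ converges to a fixed point $\alpha$ of the $\C^*$-action on $\MDol$. Denote by $W^0(\alpha)\subset\MDol$ the set of points converging to $\alpha$. Simpson \cite{Sim10} defines a corresponding set $W^1(\alpha)\subset\MdR$, which for the Hitchin section is the space of opers. Collier--Wentworth show that \emph{if $\alpha$ is stable}, then the conformal limit exists on $W^0(\alpha)$ and gives a biholomorphism onto $W^1(\alpha)$.

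Stability of $\alpha$ is what permits the use of the implicit function theorem, and it does not follow from stability of $(E,\Phi)$. For example, it fails whenever the bundle $E$ is strictly semistable. The metrics $h_R$ may then degenerate, at several different rates, in the directions of the automorphism group of $\alpha$, which need not be abelian. This leaves the question of whether the conformal limit exists in general. Our first result is that it does.

\begin{theorem}\label{thm:exist}
The conformal limit $\CL_\hbar(E,\Phi)$ exists for every polystable Higgs bundle of degree zero and every $\hbar\in\C^*$. More precisely, there is an integer $N\geq1$, depending on $(E,\Phi)$, such that $[\nabla_{R,\hbar}]$ extends to a holomorphic function of $R^{2/N}$ near $0$.
\end{theorem}

The proof gives a formula for the limit, from which we obtain the following.

\begin{theorem}\label{thm:bihol}
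For every fixed point $\alpha\in\MDol$, stable or not, the map
$$\CL_\hbar:W^0(\alpha)\to W^1(\alpha)$$
is a biholomorphism. In particular $\CL_\hbar:\MDol\to\MdR$ is a bijection.
\end{theorem}

Existence extends to other structure groups and to higher dimensions.

\begin{corollary}\label{cor:general}
Let $X$ be a smooth projective variety and $\mathbf G$ a connected complex reductive group. Every polystable $\mathbf G$-Higgs bundle on $X$ with vanishing rational Chern classes has a conformal limit in the $\mathbf G$-character variety of $X$.
\end{corollary}

All three statements rest on a regularity theorem for harmonic metrics at strictly polystable points.

\begin{theorem}\label{thm:analytic}
Let $x:(\C,0)\to\MDol$ be a holomorphic germ. Let $(\db_0,\Phi_0)$ be a polystable representative of $x(0)$, with harmonic metric $h_0$. Then there are
\begin{enumerate}
\item an integer $N\geq1$,
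\item a holomorphic family of Higgs bundles $(\db_\tau,\Phi_\tau)$ through $(\db_0,\Phi_0)$, on a fixed smooth bundle, representing $x(\tau^N)$,
\item and harmonic metrics $h_\tau$ for $(\db_\tau,\Phi_\tau)$, equal to $h_0$ at $\tau=0$,
\end{enumerate}
such that $h_\tau$ depends real analytically on $\tau$ in a full neighbourhood of $0$.
\end{theorem}

Here analyticity is meant with values in a fixed Sobolev space of arbitrarily high order. Given Theorem \ref{thm:analytic}, one may treat $\tau$ and $\bar\tau$ as independent variables, and the conformal limit turns out to be the result of setting $\bar\tau=0$.

To prove Theorem \ref{thm:analytic} we use the strategy by which Dervan--McCarthy--Sektnan construct $Z$-critical connections near a strictly polystable bundle \cite[\S4]{DMS}. They pass to the Kuranishi space of the polystable object. There the obstruction created by its automorphisms becomes a family of finite-dimensional moment maps depending on a small parameter, and stability provides the zeroes. They find these zeroes through gradient flows, which yields a bound on their distance from the origin. A bound is not enough for us, since the conformal limit divides the Higgs field $R\Phi$ by the small parameter. Our new observation is that, after a rescaling, the finite-dimensional problem reduces to another of exactly the same type for a smaller group, with no loss of analyticity. We can therefore argue by induction on the dimension of the group.

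We mention some further related work. Reductions to finite dimensions of this kind also appear in work of Sz\'ekelyhidi \cite{Sze} and Buchdahl--Schumacher \cite{BS}. Our induction follows the pattern of Kirwan's partial desingularisation \cite{Kir}, and a refinement of Kirwan's stratification governs the asymptotics of moment map flows in work of Lam \cite{Lam}. The local description of the moduli spaces that we use is due to Simpson \cite{Sim94,Sim97}, building on Goldman--Millson \cite{GM}; see Fan \cite{Fan} for an analytic treatment. When $\alpha$ is stable, our formula for the limit is that of \cite{CW}. We also recall that S.~H.~Kwong has studied conformal limits over certain strictly polystable fixed points. We have not been able to consult that work, and claim no priority in the special cases it treats.

\subsection{Outlook}
Conformal limits of parabolic Higgs bundles have been studied by Collier--Fredrickson--Wentworth \cite{CFW}. We expect our method to apply there when the weights are not generic, but we do not treat that case. Our finite-dimensional result, Theorem \ref{thm:finite}, makes no reference to Higgs bundles, which suggests the following.

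\begin{conjecture}
Along a holomorphic arc in the moduli space of K\"ahler--Einstein Fano manifolds, after a finite base change, there is a smooth family representing the arc on which K\"ahler--Einstein metrics can be chosen to vary real analytically.
\end{conjecture}

\section{Preliminaries}

Throughout, a \emph{base change} is a substitution $\tau\mapsto\tau^N$.

\subsection{Moduli spaces}\label{sec:moduli}
Fix a K\"ahler form on $C$ and a smooth bundle $E$ of rank $n$ and degree zero. A \emph{$\lambda$-connection} consists of a holomorphic structure $\db$ on $E$ and an operator $\mathsf D:\Omega^0(E)\to\Omega^{1,0}(E)$ satisfying
$$\mathsf D(fs)=\lambda\,\partial f\otimes s+f\,\mathsf Ds,\qquad \db\mathsf D+\mathsf D\db=0.$$
We write it as the single operator $\db+\mathsf D$. For $\lambda=0$ this is a Higgs bundle, and for $\lambda=1$ a flat connection. We use the following standard facts.

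\begin{enumerate}
\item Polystable $\lambda$-connections have a quasi-projective moduli space $\MHod\to\C$, constructed by geometric invariant theory. Its fibres over $0$ and $1$ are $\MDol$ and $\MdR$. It carries the linearised $\C^*$-action $t\cdot[\db+\mathsf D]=[\db+t\mathsf D]$. For each $y\in\MHod$, the map $t\mapsto t\cdot y$ extends holomorphically over $t=0$ \cite{Sim94,Sim97,Sim10}.
\item A Higgs bundle of degree zero is polystable if and only if it admits a \emph{harmonic metric}, that is, a solution of $F_h+[\Phi,\Phi^{*_h}]=0$. This metric is unique up to automorphisms of the Higgs bundle. The connection $d_A+\zeta^{-1}\Phi+\zeta\Phi^{*_h}$, with $A$ the Chern connection, is then flat for all $\zeta\in\C^*$ \cite{Hit,Sim88}.
\item The space $\MdR$ is biholomorphic to the character variety \cite{Sim94}. Hence traces of holonomies along finitely many loops embed it as a closed subvariety of an affine space.
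\end{enumerate}

For a fixed point $\alpha$, let $W(\alpha)\subset\MHod$ be the set of $y$ with $\lim_{t\to0}t\cdot y=\alpha$, given its reduced structure. Let $W^\lambda(\alpha)$ be its fibre over $\lambda$. By (1), the sets $W^0(\alpha)$ partition $\MDol$ and the sets $W^1(\alpha)$ partition $\MdR$.

\subsection{Kuranishi theory}\label{sec:kuranishi}
Let $\alpha=(\db_0,\Phi_0)$ be a polystable Higgs bundle with harmonic metric $h_0$ and Chern connection $\db_0+\partial_0$. On $\End E$-valued forms, the operators
$$D''=\db_0+\Phi_0,\qquad D'=\partial_0+\Phi_0^*$$
square to zero and anticommute. They satisfy the K\"ahler identity $(D'')^*=-i[\Lambda,D']$ and have the same Laplacian $\Delta$ \cite{Sim92}. We write $\Pi$ for the harmonic projection and $\Delta^{-1}$ for the Green operator.

The automorphism group $G$ of $\alpha$ is a product of general linear groups. It is the complexification of the group $K$ of unitary automorphisms, and it commutes with $D'$ and $D''$. Its Lie algebra is $\mfg=\ker\Delta\subset\Omega^0(\End E)$. Let $V$ be the space of harmonic one-forms, which is a representation of $G$.

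We complete one-forms in $L^2_k$ and gauge transformations in $L^2_{k+1}$, for a fixed $k\geq3$. A one-form $\eta$ will always be split as $\eta=\beta+\varphi$, with $\beta$ of type $(0,1)$ and $\varphi$ of type $(1,0)$. The operator
$$D''+\lambda D'+\eta=(\db_0+\lambda\Phi_0^*+\beta)+(\lambda\partial_0+\Phi_0+\varphi)$$
is a $\lambda$-connection exactly when $(D''+\lambda D')\eta+\eta\wedge\eta=0$. In particular, it is one for every $\lambda$ when
\begin{equation}\label{eq:slice}
D'\eta=0,\qquad D''\eta+\eta\wedge\eta=0.
\end{equation}
On a curve, $D'\eta=0$ is the usual gauge condition $(D'')^*\eta=0$.

The \emph{Kuranishi map} is the holomorphic map $\kappa(v)=v+O(|v|^2)$, defined on a ball in $V$ by
$$\kappa(v)=v-(D'')^*\Delta^{-1}\big(\kappa(v)\wedge\kappa(v)\big).$$
Each term of its power series is $G$-equivariant. So $\kappa(gv)=g\kappa(v)g^{-1}$ whenever $v$ and $gv$ lie in the ball. By the K\"ahler identity $\kappa(v)-v$ is $D'$-exact, and hence
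$$D'\kappa(v)=0,\qquad D''\kappa(v)+\kappa(v)\wedge\kappa(v)=\Pi(v\wedge v).$$
The small solutions of \eqref{eq:slice} are precisely the forms $\kappa(v)$, for $v$ a small element of the $G$-invariant cone
$$Z=\{v\in V:\Pi(v\wedge v)=0\}.$$

The next result is a form of Simpson's isosingularity principle; see \cite[\S10]{Sim94} and \cite[Theorem 9.1]{Sim97}.

\begin{proposition}\label{prop:local}
The map $v\mapsto[D''+\kappa(v)]$ identifies the germ of $Z\git G$ at $0$ with the germ of $\MDol$ at $\alpha$. There is an open embedding $\Theta$ of a neighbourhood of $(\alpha,0)\in\MDol\times\C$ into $\MHod$ such that
$$\Theta([D''+\eta],\lambda)=[D''+\lambda D'+\eta]$$
for all small $\lambda$ and all small solutions $\eta$ of \eqref{eq:slice}. If $\alpha$ is a fixed point, then $\Theta(t\cdot x,t\lambda)=t\cdot\Theta(x,\lambda)$ for $|t|=1$.
\end{proposition}

\begin{proof}
We have $D'(D''+\lambda D')=D'D''$, and on sections $\Lambda D'D''$ is a non-zero multiple of $\Delta$. So by the implicit function theorem, any deformation $D''+\lambda D'+\eta$ of $\alpha$ can be put in the gauge $D'\eta=0$. In this gauge it satisfies \eqref{eq:slice}. Thus the $G$-equivariant family $D''+\lambda D'+\kappa(v)$ over the germ of $Z\times\C$ is a miniversal deformation of $\alpha$ as a $\lambda$-connection, with $\lambda$ allowed to vary.

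The classifying map of this family is invariant, so it factors holomorphically through $(Z\git G)\times\C$ \cite{Luna76}. Luna's slice theorem \cite{Luna73} identifies the completed local ring of $\MHod$ at a polystable point with the ring of invariants of its equivariant miniversal deformation, as in \cite[\S10]{Sim94}. The induced map $(Z\git G)\times\C\to\MHod$ is therefore an isomorphism on completed local rings, and hence an isomorphism of germs. Restricting to $\lambda=0$ gives the first claim, and the second follows.

Suppose that $\alpha$ is fixed and $|t|=1$. By uniqueness of harmonic metrics there is a unitary $g$, preserving $\db_0$, with $g\Phi_0g^{-1}=t^{-1}\Phi_0$. Then $g\Phi_0^*g^{-1}=t\Phi_0^*$. Conjugation by $g$ takes $t\cdot(D''+\lambda D'+\eta)$ to $D''+t\lambda D'+\eta_t$, where $\eta_t=g(\beta+t\varphi)g^{-1}$ does not depend on $\lambda$. The form $\eta_t$ again solves \eqref{eq:slice}, which proves the last claim.
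\end{proof}

\subsection{Arcs in quotients}
We also need the usual semistable reduction of geometric invariant theory; compare \cite[Lemma 5.3]{Mum}.

\begin{lemma}\label{lem:reduction}
Let a reductive group $G$ act on an affine variety $Y$, with quotient $\pi:Y\to Y\git G$. Let $q:(\C,0)\to Y\git G$ be a holomorphic germ. After a base change, $q$ has a holomorphic lift $w$ such that the orbit of $w(0)$ is closed. If a meromorphic lift $z$ of $q$ is given, we may arrange that $w(\tau)\in G\cdot z(\tau)$ for small $\tau\neq0$.
\end{lemma}

\begin{proof}
Put $\mathcal O=\C\{\tau\}$. Every finite extension of its fraction field is obtained by a base change. Since $\pi$ is surjective, we may therefore assume that $z$ is given.

Let $Y'\subset Y\times\Spec\mathcal O$ be the closure of the orbit of $z$. As $G$ is reductive, every invariant function on $Y'$ extends to an invariant function on $Y\times\Spec\mathcal O$. Its value on $z$ lies in $\mathcal O$, since $q$ is holomorphic. So $Y'\to\Spec\mathcal O$ is a good quotient, and in particular is surjective.

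The special fibre of $Y'$ is thus a non-empty closed invariant subset of $\pi^{-1}(q(0))$, so it contains the closed orbit. Choose a curve in $Y'$ through a point of the closed orbit, whose generic point lies in the orbit of $z$. Normalising a branch of this curve gives $w$.
\end{proof}

\section{Conformal limits from analytic families}\label{sec:limits}

In this section we assume Theorem \ref{thm:analytic} and deduce our other results. Fix a polystable Higgs bundle $(E,\Phi)$ with class $x\in\MDol$. Put $\alpha=\lim_{t\to0}t\cdot x$, and use the notation of Section \ref{sec:kuranishi} at $\alpha$.

Apply Theorem \ref{thm:analytic} to the germ $t\mapsto t\cdot x$. We obtain a holomorphic family $D''+\eta(\tau)$ with $\eta(0)=0$, together with harmonic metrics $h_0(H(\tau)\,\cdot,\cdot)$. For $\tau\neq0$ these Higgs bundles are polystable and represent $\tau^N\cdot x$, so they are isomorphic to $(E,\tau^N\Phi)$.

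Since $H$ is real analytic, there is a holomorphic function $H(\tau,\sigma)$ on a bidisc $|\tau|,|\sigma|<\varepsilon$ whose restriction to $\sigma=\bar\tau$ is $H(\tau)$. It satisfies $H(0,0)=\Id$ and $H(\tau,\sigma)^*=H(\bar\sigma,\bar\tau)$. The gauge transformation $H(\tau,0)$ is holomorphic in $\tau$, and applying it replaces $H(\tau,\sigma)$ by
$$H(0,\sigma)^{-1}H(\tau,\sigma)H(\tau,0)^{-1}.$$
So we may assume that
\begin{equation}\label{eq:gauge}
H(\tau,0)=\Id.
\end{equation}

Writing $H=H(\tau,\sigma)$, define
\begin{align*}
\db_\tau&=\db_0+\beta(\tau),&
\partial_{\tau,\sigma}&=H^{-1}\circ\big(\partial_0-\beta(\bar\sigma)^*\big)\circ H,\\
\Phi_\tau&=\Phi_0+\varphi(\tau),&
\Phi^\dagger_{\tau,\sigma}&=H^{-1}\big(\Phi_0+\varphi(\bar\sigma)\big)^*H,
\end{align*}
where adjoints are taken with respect to $h_0$. These all depend holomorphically on $(\tau,\sigma)$. When $\sigma=\bar\tau$, the operator $\db_\tau+\partial_{\tau,\sigma}$ is the Chern connection of the harmonic metric, and $\Phi^\dagger_{\tau,\sigma}$ is the adjoint of $\Phi_\tau$ for that metric.

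A holomorphic function vanishing on $\sigma=\bar\tau$ vanishes identically. Hitchin's equation
\begin{equation}\label{eq:complexhitchin}
[\db_\tau,\partial_{\tau,\sigma}]+[\Phi_\tau,\Phi^\dagger_{\tau,\sigma}]=0
\end{equation}
therefore holds on the whole bidisc. For the same reason, the connection
$$\nabla(\tau,\sigma,\zeta)=\db_\tau+\partial_{\tau,\sigma}+\zeta^{-1}\Phi_\tau+\zeta\,\Phi^\dagger_{\tau,\sigma}$$
is flat for all $\zeta\in\C^*$. Let $F(\tau,\sigma,\zeta)\in\MdR$ be its class. Holonomy depends holomorphically on the connection, so $F$ is a holomorphic map. It is important that the bidisc does not depend on $\zeta$.

\begin{lemma}\label{lem:symmetry}
Let $u\in\C^*$, and suppose that $(\tau,\sigma)$ and $(u\tau,u^{-1}\sigma)$ both lie in the bidisc. Then
$$F(u\tau,u^{-1}\sigma,u^N\zeta)=F(\tau,\sigma,\zeta).$$
\end{lemma}

\begin{proof}
Let $\tau\neq0$ and put $R=|\tau|^N$. The Higgs bundles $(E,\tau^N\Phi)$ and $(E,R\Phi)$ have the same harmonic metrics. By uniqueness,
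\begin{equation}\label{eq:real}
F(\tau,\bar\tau,\zeta)=\big[d_{A_R}+\zeta^{-1}\tau^N\Phi+\zeta\bar\tau^N\Phi^{*_{h_R}}\big].
\end{equation}
This proves the identity when $|u|=1$ and $\sigma=\bar\tau$. It follows for $|u|=1$ and all $(\tau,\sigma)$, by holomorphicity. Finally, for fixed $(\tau,\sigma,\zeta)$, the permitted values of $u$ form an annulus containing the unit circle, and the left hand side is holomorphic in $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Put $r=R^{1/N}$ and fix $0<c<\varepsilon$. Equation \eqref{eq:real}, and then Lemma \ref{lem:symmetry} with $u=c/r$, give for small $r$
$$[\nabla_{R,\hbar}]=F(r,r,\hbar r^N)=F(c,r^2/c,\hbar c^N).$$
The right hand side is holomorphic in $r^2$ near $0$. In particular the limit exists, and
\begin{equation}\label{eq:limit}
\CL_\hbar(x)=F(c,0,\hbar c^N).\qedhere
\end{equation}
\end{proof}

We next identify the limit.

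\begin{proposition}\label{prop:formula}
For all sufficiently small $t>0$, we have
$$\CL_\hbar(x)=(\hbar t)^{-1}\cdot\Theta(t\cdot x,\hbar t).$$
\end{proposition}

\begin{proof}
By \eqref{eq:gauge} and $\eta(0)=0$, we have $\partial_{\tau,0}=\partial_0$ and $\Phi^\dagger_{\tau,0}=\Phi_0^*$. At $\sigma=0$, Equation \eqref{eq:complexhitchin} thus reads $D'\eta(\tau)=0$. So for small $c$, the form $\eta(c)$ is a small solution of \eqref{eq:slice}. It represents $t\cdot x$, where $t=c^N$. Moreover
$$\nabla(c,0,\zeta)=\big(\db_0+\zeta\Phi_0^*+\beta(c)\big)+\zeta^{-1}\big(\zeta\partial_0+\Phi_0+\varphi(c)\big),$$
which is the image of the $\zeta$-connection $D''+\zeta D'+\eta(c)$ under the action of $\zeta^{-1}$. Now take $\zeta=\hbar t$, and use \eqref{eq:limit} and Proposition \ref{prop:local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bihol}]
Let $\C^*$ act diagonally on $\MDol\times\C$, so that the attracting set of $(\alpha,0)$ is $W^0(\alpha)\times\C$. In either $\MDol\times\C$ or $\MHod$, an invariant affine neighbourhood of the fixed point embeds equivariantly in a representation, with the fixed point at the origin. The attracting set is then the intersection with the subspace of positive weights. In particular, its intersection with a small ball is preserved by all $t$ with $|t|\leq1$.

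Let $y\in W^0(\alpha)\times\C$ lie in such a ball. The map $t\mapsto\Theta(t\cdot y)$ is holomorphic on a neighbourhood of the closed unit disc. It equals $t\cdot\Theta(y)$ when $|t|=1$, and hence whenever $0<|t|\leq1$. Letting $t\to0$ shows that $\Theta(y)\in W(\alpha)$. The same argument applies to $\Theta^{-1}$.

It follows that for any $y\in W^0(\alpha)\times\C$, the point $\widehat\Theta(y)=t^{-1}\cdot\Theta(t\cdot y)$ does not depend on the small number $t$. This defines a biholomorphism
$$\widehat\Theta:W^0(\alpha)\times\C\to W(\alpha)$$
over $\C$, whose inverse is obtained from $\Theta^{-1}$ in the same way. By Proposition \ref{prop:formula} we have $\CL_\hbar(x)=\hbar^{-1}\cdot\widehat\Theta(x,\hbar)$, which is a biholomorphism from $W^0(\alpha)$ onto $W^1(\alpha)$. As $\alpha$ varies, these sets partition the two moduli spaces.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:general}]
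First let $\mathbf G=\GL_n$. By the Lefschetz theorem, there is a smooth curve $C\subset X$ with $\pi_1(C)\to\pi_1(X)$ surjective. Since the Chern classes vanish, the metrics $h_R$ are pluriharmonic \cite{Sim92}, and so restrict to harmonic metrics on $C$. Theorem \ref{thm:exist} then shows that the trace of the holonomy of $\nabla_{R,\hbar}$ along any loop converges.

In general, choose an embedding $\mathbf G\subset\GL_n$. Harmonic metrics induce harmonic metrics on the associated vector bundle, so the image of $[\nabla_{R,\hbar}]$ in the $\GL_n$-character variety converges. The map between the two character varieties is finite \cite{Vin}, and $[\nabla_{R,\hbar}]$ is continuous in $R>0$ \cite{Sim94,Sim97}. Its set of limit points as $R\to0$ is therefore non-empty, connected and finite, so it is a single point.
\end{proof}

\section{Existence of analytic families of harmonic metrics}

It remains to prove Theorem \ref{thm:analytic}. We use the notation of Section \ref{sec:kuranishi} at $\alpha=x(0)$, which need not be a fixed point.

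\begin{definition}
Let a complex Lie group $G$ act linearly on $V$, and let $\Psi$ be a smooth real function on an open subset of $V$. We say that $v$ is \emph{balanced} for $\Psi$ if $d\Psi_v(\xi v)=0$ for all $\xi\in\mfg$.
\end{definition}

When $\Psi$ is a K\"ahler potential invariant under a maximal compact subgroup, the balanced points are the zeroes of the associated moment map.

\subsection{Solving modulo automorphisms, and the stable case}
For any one-form $\eta=\beta+\varphi$, put $\eta^\dagger=\varphi^*-\beta^*$ and
$$\mu(\eta)=i\Lambda\big(D'\eta+D''\eta^\dagger+\eta\wedge\eta^\dagger+\eta^\dagger\wedge\eta\big).$$
This is $i\Lambda(F+[\Phi,\Phi^*])$ for the pair $(\db_0+\beta,\Phi_0+\varphi)$ and the metric $h_0$. We do not require the Higgs field to be holomorphic here. A complex gauge transformation $g$ acts on $\eta$ by conjugating $D''+\eta$. The equation $\mu(g\cdot\eta)=0$ says that $h_0(g\,\cdot,g\,\cdot)$ solves Hitchin's equation for $\eta$.

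Let $\mathcal M(\eta,g)$ be Donaldson's functional \cite{Sim88}. It vanishes for unitary $g$, and for Hermitian $s$ it satisfies
$$\mathcal M(\eta,g'g)=\mathcal M(\eta,g)+\mathcal M(g\cdot\eta,g'),\qquad
\mathcal M(\eta,e^s)=\int_0^1\langle\mu(e^{ts}\cdot\eta),s\rangle_{L^2}\,dt.$$
The last formula shows that $\mathcal M(\eta,e^s)$ is real analytic in $(\eta,s)$.

\begin{proposition}\label{prop:potential}
On a ball in $V$ there are a $K$-invariant real analytic function $\Psi(v)=\frac12\|v\|^2+O(|v|^3)$, and a real analytic family of Hermitian endomorphisms $s(v)$ with $s(0)=0$, such that
$$\mu\big(e^{s(v)}\cdot\kappa(v)\big)=0$$
whenever $v$ is balanced for $\Psi$.
\end{proposition}

\begin{proof}
Let $\xi\in i\mfk$. Since $D'\xi=D''\xi=0$, the terms of $\mu(\eta)$ which are linear in $\eta$ are orthogonal to $\xi$. Hence
$$\langle\mu(\eta),\xi\rangle=\langle[\xi,\eta],\eta\rangle=\tfrac12\,\tfrac{d}{dt}\big|_{t=0}\|e^{t\xi}\cdot\eta\|^2.$$
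It follows that $\mathcal M(\eta,\gamma)=\frac12(\|\gamma\cdot\eta\|^2-\|\eta\|^2)$ for $\gamma\in G$. The function $f(\eta,g)=\frac12\|\eta\|^2+\mathcal M(\eta,g)$ therefore satisfies
\begin{equation}\label{eq:cocycle}
f(\gamma\cdot\eta,g)=f(\eta,g\gamma)\qquad\text{for }\gamma\in G.
\end{equation}

Let $\mathcal P$ be the space of Hermitian endomorphisms orthogonal to $\mfg$. The derivative of $s\mapsto f(\eta,e^s)$ in the direction $\dot s$ is $\langle\mu(e^s\cdot\eta),T_s\dot s\rangle$, where $T_s=\sinh(\ad s)/\ad s$. So $s\in\mathcal P$ is a critical point of $f(\kappa(v),e^s)$ on $\mathcal P$ exactly when
$$(1-\Pi)\,T_s\,\mu\big(e^s\cdot\kappa(v)\big)=0.$$
The left hand side is real analytic in $(v,s)$. Its derivative in $s$ at the origin is $2\Delta$, which is an isomorphism from the $L^2_{k+1}$-completion of $\mathcal P$ to the $L^2_{k-1}$-completion. The analytic implicit function theorem gives a unique small solution $s(v)$, which is real analytic and $K$-equivariant. Since $\mu(\kappa(v))=O(|v|^2)$, we have $s(v)=O(|v|^2)$. Thus
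$$\Psi(v)=f\big(\kappa(v),e^{s(v)}\big)$$
is $K$-invariant, real analytic and has the stated expansion.

Suppose that $v$ is balanced. By \eqref{eq:cocycle}, for $s\in\mathcal P$ and small $\xi\in i\mfk$ we have
$$f(\kappa(v),e^se^\xi)=f(\kappa(e^\xi v),e^s).$$
At $(s,\xi)=(s(v),0)$ this function is critical in $s$. Its derivative in $\xi$ is then that of $\Psi(e^\xi v)$, so it is also critical in $\xi$. Hence, with $s=s(v)$, the endomorphism $\mu(e^s\cdot\kappa(v))$ is orthogonal to
$$T_s\dot s+\cosh(\ad s)\xi\qquad\text{for all }\dot s\in\mathcal P,\ \xi\in i\mfk.$$
For small $s$ this expression is a small perturbation of $\dot s+\xi$, so it ranges over all Hermitian endomorphisms. The result follows.
\end{proof}

If $\alpha$ is stable, then $G=\C^*$ acts trivially on $V$ and every point is balanced. In this case Propositions \ref{prop:local} and \ref{prop:potential} already prove Theorem \ref{thm:analytic}, with $N=1$.

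\subsection{The general case: finite-dimensional results}
In this subsection $K$ is any compact Lie group, $G$ is its complexification and $V$ is any finite-dimensional representation of $G$. For the induction to close, the potential must be allowed to depend on $\tau$.

\begin{definition}
An \emph{admissible potential} is a real analytic function $\Psi(\tau,v)$, defined near the origin of $\C\times V$, which is real-valued and $K$-invariant, and whose complex Hessian in $v$ is positive definite at the origin.
\end{definition}

\begin{theorem}\label{thm:finite}
Let $\Psi$ be an admissible potential, and let $v:(\C,0)\to(V,0)$ be a holomorphic germ. Then there are an integer $N\geq1$, a holomorphic germ $\tilde v:(\C,0)\to(V,0)$ and a real analytic germ $g:(\C,0)\to(G,1)$ such that, for all small $\tau$,
\begin{enumerate}
\item $\tilde v(\tau)$ lies in the closure of $G\cdot v(\tau^N)$;
\item $g(\tau)\tilde v(\tau)$ is balanced for $\Psi(\tau^N,\cdot)$.
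\end{enumerate}
\end{theorem}

\begin{example}
The base change cannot be avoided. Let $\C^*$ act on $\C^2$ with weights $1$ and $-1$, and take $\Psi=|v|^2$ and $v(\tau)=(\tau,\tau^2)$. The balanced points in the orbit of $v(\tau)$ have squared norm $2|\tau|^3$, which is not real analytic.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We argue by induction on $\dim G$. If $\dim G=0$, every point is balanced. We may replace $G$ by its identity component. Admissibility is preserved by base change, so we make base changes without altering the notation.

\smallskip
\emph{Step 1: normalising the potential.}
Split $V=V^G\oplus V'$ equivariantly, and write $v(\tau)=v^G(\tau)+v'(\tau)$. The function $\Psi(\tau,v^G(\tau)+\cdot\,)$ is an admissible potential on $V'$, and it suffices to prove the result for this potential and $v'$. So we may assume that $V^G=0$.

Expand $\Psi=\sum_{i,j\geq0}\Psi_{ij}$, where $\Psi_{ij}$ is a polynomial of bidegree $(i,j)$ in $(v,\bar v)$ with coefficients real analytic in $\tau$. Each $\Psi_{ij}$ is $K$-invariant. The terms $\Psi_{i0}$ are holomorphic in $v$, so they are $G$-invariant, and so are their conjugates $\Psi_{0i}$. Discarding these terms does not change the balanced points. We may therefore assume that
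\begin{equation}\label{eq:mixed}
\Psi=\sum_{i,j\geq1}\Psi_{ij}.
\end{equation}
We give $V$ the $K$-invariant Hermitian inner product defined by $\|w\|^2=\Psi_{11}(0,w)$.

\smallskip
\emph{Step 2: rescaling.}
Let $p_1,\dots,p_l$ be homogeneous generators of $\C[V]^G$ of positive degree. If every $p_j(v(\tau))$ vanishes identically, then $0$ lies in the closure of each orbit $G\cdot v(\tau)$. In that case we take $\tilde v=0$ and $g=1$. Otherwise put
$$a=\min_j\frac{\ord_{\tau=0}\,p_j(v(\tau))}{\deg p_j}>0,$$
which we make an integer by a base change.

The image of $\tau^{-a}v(\tau)$ in $V\git G$ extends holomorphically over $\tau=0$, and its value there is not the image of the origin. By Lemma \ref{lem:reduction}, after a further base change there is a holomorphic germ $w$ such that
$$\tau^aw(\tau)\in G\cdot v(\tau)\quad\text{for }\tau\neq0,$$
and such that $w_0=w(0)$ is non-zero and has closed orbit. Translating by a constant element of $G$, we may assume that $w_0$ has minimal norm in its orbit.

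By the Kempf--Ness theorem \cite{KN}, the stabiliser $G_1$ of $w_0$ is the complexification of $K_1=K\cap G_1$. Since $G$ is connected, $V^G=0$ and $w_0\neq0$, we have $\dim G_1<\dim G$.

Now define
$$\Psi_1(\tau,w)=|\tau|^{-2a}\,\Psi(\tau,\tau^aw)=\sum_{i,j\geq1}\tau^{a(i-1)}\bar\tau^{a(j-1)}\Psi_{ij}(\tau,w).$$
Because of \eqref{eq:mixed}, no negative powers occur. So for $w$ in any fixed ball, $\Psi_1$ is real analytic across $\tau=0$, with $\Psi_1(0,w)=\|w\|^2$. For $\tau\neq0$, a point $w$ is balanced for $\Psi_1(\tau,\cdot)$ exactly when $\tau^aw$ is balanced for $\Psi(\tau,\cdot)$.

\smallskip
\emph{Step 3: reduction to the stabiliser.}
Let $S=(\mfg\, w_0)^\perp$. This is a $K_1$-invariant complex subspace, hence a representation of $G_1$. The map $(\gamma,y)\mapsto\gamma(w_0+y)$ from $G\times S$ to $V$ is a submersion at $(1,0)$. So there is a holomorphic germ $y:(\C,0)\to(S,0)$ with
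$$w_0+y(\tau)\in G\cdot w(\tau).$$

Let $\mfp$ be a $K_1$-invariant complement to $i\mfk_1$ in $i\mfk$, and consider the function
$$u\mapsto\Psi_1\big(\tau,e^u(w_0+y)\big)$$
on $\mfp$. When $\tau=0$ and $y=0$, it has a critical point at $u=0$ with Hessian $4\|uw_0\|^2$, which is positive definite on $\mfp$. The analytic implicit function theorem gives a unique small critical point $u(\tau,y)$, which is real analytic and $K_1$-equivariant. Put
$$\Psi_2(\tau,y)=\Psi_1\big(\tau,e^{u(\tau,y)}(w_0+y)\big).$$

We claim that $\Psi_2$ is an admissible potential for the action of $K_1$ on $S$. Only the condition on the Hessian needs to be checked. For $\xi\in i\mfk$ we have $\langle\xi w_0,w_0\rangle=0$ by minimality, and $\langle\xi w_0,y\rangle=0$ by the definition of $S$. So
$$\tfrac{d}{dt}\big|_{t=0}\|e^{t\xi}(w_0+y)\|^2=2\langle\xi y,y\rangle.$$
Hence $u(0,y)=O(|y|^2)$ and $\Psi_2(0,y)=\|w_0+y\|^2+O(|y|^4)$, which proves the claim.

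Next, suppose that $\tau$ and $y$ are small and that $y$ is balanced for $\Psi_2(\tau,\cdot)$ under $G_1$. We claim that $e^{u(\tau,y)}(w_0+y)$ is balanced for $\Psi_1(\tau,\cdot)$ under $G$. Consider the function
$$(k,u,\gamma)\mapsto\Psi_1\big(\tau,ke^u\gamma(w_0+y)\big)=\Psi_1\big(\tau,e^u(w_0+\gamma y)\big)$$
on $K\times\mfp\times G_1$, near the point $(1,u(\tau,y),1)$. It is independent of $k$, and it is critical in $u$ at this point. Its derivative in $\gamma$ is therefore that of $\Psi_2(\tau,\gamma y)$, which vanishes. Since $\mfk+\mfp+\mfg_1=\mfg$, the map $(k,u,\gamma)\mapsto ke^u\gamma$ is a submersion to $G$ at $(1,u,1)$ for small $u$. The claim follows.

\smallskip
\emph{Step 4: conclusion.}
Apply the inductive hypothesis to $G_1$, $S$, $\Psi_2$ and $y(\tau)$. After a base change we obtain a holomorphic germ $\tilde y$ and a real analytic germ $g_1$ with values in $G_1$. They satisfy $\tilde y(0)=0$ and $g_1(0)=1$, the point $\tilde y(\tau)$ lies in the closure of $G_1\cdot y(\tau)$, and $g_1(\tau)\tilde y(\tau)$ is balanced for $\Psi_2(\tau,\cdot)$. Put
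$$\tilde v(\tau)=\tau^a\big(w_0+\tilde y(\tau)\big),\qquad
g(\tau)=\exp\Big(u\big(\tau,g_1(\tau)\tilde y(\tau)\big)\Big)\,g_1(\tau).$$
Then $\tilde v$ is holomorphic with $\tilde v(0)=0$, and $g$ is real analytic with $g(0)=1$. As $G_1$ fixes $w_0$, the point $\tilde v(\tau)$ lies in the closure of $G\cdot\tau^a(w_0+y(\tau))=G\cdot v(\tau)$ for $\tau\neq0$. By Steps 2 and 3, the point $g(\tau)\tilde v(\tau)$ is balanced for $\Psi(\tau,\cdot)$. At $\tau=0$ both statements are trivial.
\end{proof}

\subsection{The general case: returning to Hitchin's equation}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
By Proposition \ref{prop:local}, we may regard $x$ as a germ in $Z\git G$ through the image of the origin. The only closed orbit over this point is $\{0\}$. So after a base change, Lemma \ref{lem:reduction} lifts $x$ to a holomorphic germ $v:(\C,0)\to(Z,0)$.

The function $\Psi$ of Proposition \ref{prop:potential} is an admissible potential, independent of $\tau$. Let $\tilde v$ and $g$ be given by Theorem \ref{thm:finite}, and let $N$ be the total degree of the base changes made. Since $Z$ is closed and $G$-invariant, $\tilde v(\tau)$ lies in $Z$. Since invariant polynomials are constant on orbit closures, its image in $Z\git G$ is $x(\tau^N)$. Thus
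$$\db_\tau+\Phi_\tau=D''+\kappa(\tilde v(\tau))$$
is a holomorphic family of Higgs bundles through $\alpha$ representing $x(\tau^N)$.

Put $\gamma(\tau)=e^{s(g(\tau)\tilde v(\tau))}g(\tau)$. This is a real analytic family of gauge transformations with $\gamma(0)=\Id$. The point $g(\tau)\tilde v(\tau)$ is balanced and $\kappa$ is equivariant, so Proposition \ref{prop:potential} gives
$$\mu\big(\gamma(\tau)\cdot\kappa(\tilde v(\tau))\big)=0.$$
Hence $h_\tau=h_0(\gamma(\tau)\,\cdot,\gamma(\tau)\,\cdot)$ is a harmonic metric for $(\db_\tau,\Phi_\tau)$. It is smooth by elliptic regularity, equals $h_0$ at $\tau=0$, and depends real analytically on $\tau$.
\end{proof}

\end{document}
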